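\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\Sig}{\boldsymbol{\Sigma}^1_2}
\newcommand{\res}{{\upharpoonright}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}{Claim}

\newenvironment{claimproof}{\par\noindent{\em Proof of claim.}\ }{\hfill$\rule{0.40em}{0.40em}$\par\smallskip}

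\begin{document}

\begin{abstract}
We show that every $\Sig$ quasi-order is realized by Borel reducibility on a Borel family of countable Borel equivalence relations, which can even be taken treeable. As a consequence, the whole reducibility hierarchy of Borel equivalence relations embeds into its countable treeable part.
\end{abstract}

\title[Borel reducibility is a complete quasi-order]{Borel reducibility among countable Borel equivalence relations is a complete $\Sig$ quasi-order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The countable Borel equivalence relations are the orbit equivalence relations of Borel actions of countable groups. They are compared by Borel reducibility $\leq_B$, and a basic problem is to determine how complicated this quasi-order is. Adams and Kechris~\cite{AK} embedded into it the Borel sets of reals under inclusion, and hence every Borel quasi-order. They also proved that, in terms of Borel codes, reducibility and bireducibility are $\Sig$-complete \emph{as sets of pairs}. Refining their technique, Gao~\cite{gao} reduced every analytic equivalence relation to bireducibility. For treeable relations, continuum many incomparable examples were first found by Hjorth~\cite{hjorth}, and Conley and Miller~\cite{CM} extended the complexity results of~\cite{AK} to this class. In another direction, Chen and Kechris~\cite{CK} embedded the Borel sets under inclusion into the universally structurable relations.

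\smallskip

Completeness as a set says nothing about which quasi-orders embed. The results above leave open whether $\leq_B$ on countable Borel equivalence relations is complete \emph{as a $\Sig$ quasi-order}, that is, whether every $\Sig$ quasi-order is Borel reducible to it. They also leave open the corresponding problem for bireducibility. We answer both affirmatively.

\smallskip

We write $E\sqsubseteq^i_B F$ if $E$ is Borel isomorphic to the restriction of $F$ to an invariant Borel set. A Borel homomorphism from $E$ to $F$ is \emph{smooth} if $E$ is smooth on each of its fibres. Every reduction is a smooth homomorphism, so the next theorem covers $\leq_B$ together with all other notions of comparison lying between these two.

\begin{theorem}\label{th_main}
Let $R$ be a $\Sig$ quasi-order on a standard Borel space $Q$. There is a Borel family $(E_x)_{x\in Q}$ of countable Borel equivalence relations such that, for all $x,y\in Q$:
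\begin{enumerate}[(1)]
\item if $xRy$, then $E_x\sqsubseteq^i_B E_y$;
\item if there is a smooth Borel homomorphism from $E_x$ to $E_y$, then $xRy$.
\end{enumerate}
In particular $xRy\iff E_x\leq_B E_y$, so Borel reducibility among countable Borel equivalence relations is a complete $\Sig$ quasi-order.
\end{theorem}

If in (2) we consider only reductions, we can make the relations treeable.

\begin{theorem}\label{th_tree}
Let $R$ be a $\Sig$ quasi-order on a standard Borel space $Q$. There is a Borel family $(F_x)_{x\in Q}$ of orbit equivalence relations of free Borel actions of the free group $\mathbb F_2$ such that
\[ xRy\iff F_x\sqsubseteq^i_B F_y\iff F_x\leq_B F_y. \]
\end{theorem}

\begin{corollary}\label{cor_main}
\begin{enumerate}[(1)]
\item Borel bireducibility and Borel isomorphism of treeable countable Borel equivalence relations are complete $\Sig$ equivalence relations.
\item The quasi-order of all Borel equivalence relations under $\leq_B$ embeds into that of the treeable countable ones.
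\item Every $\Sig$ quasi-order embeds into the universally structurable countable Borel equivalence relations under $\leq_B$.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{th_main} has two steps. Section~\ref{sec_Z} represents $R$ by equivariant Borel maps between free actions of $\Z$. Transitivity is handled by concatenating witnesses, as in the normal form of Louveau and Rosendal~\cite{LR} for analytic quasi-orders. Incorrect witnesses are detected by non-dominating sets, a device which Todor\v{c}evi\'c and Vidny\'anszky~\cite{TV} used to prove $\Sig$-completeness of sets. Earlier complexity results for Borel actions of $\Z$ are due to Clemens~\cite{clemens} and Gao~\cite{gao}.

Orbit equivalence relations of $\Z$-actions are hyperfinite, and so they forget almost everything about the action. The second step, in Section~\ref{sec_groups}, produces equivalence relations that remember it. Here we use the idea with which Gao, Li, Nies and Paolini~\cite{GLNP} proved the completeness of epimorphism between countable groups. They attach to a graph a Coxeter group with one block $S_5$ for each vertex. Vertices are recovered as conjugacy classes of blocks and edges from commuting torsion elements, and a homomorphism either kills or preserves the simple subgroup of each block. We give a version of their construction for oriented graphs. Applied to the oriented line, it yields a group whose endomorphisms with finite kernel have a well-defined translation number. Popa's cocycle superrigidity theorem~\cite{popa}, used in the manner of Thomas~\cite{thomas}, extracts such endomorphisms from a smooth homomorphism, and the translation number then selects one point in each target orbit.

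For Theorem~\ref{th_tree} superrigidity is not available. In Section~\ref{sec_tree} we keep the first step, and replace the Coxeter groups and Popa's theorem by the projective separability theorem of~\cite{CM}.

We do not know the answer to the next question.

\begin{question}
Does Theorem~\ref{th_tree} hold with an arbitrary countable non-amenable group in place of $\mathbb F_2$?
\end{question}

\section{Preliminaries}

Our reference for descriptive set theory is~\cite{kechris}. All spaces are standard Borel. A Borel equivalence relation is \emph{countable} if its classes are countable, and \emph{treeable} if its classes are the components of an acyclic Borel graph. Free Borel actions of $\mathbb F_2$ induce treeable relations.

\begin{definition}
Let $E,F$ be Borel equivalence relations on $X,X'$, and let $f\colon X\to X'$ be Borel.
\begin{enumerate}[(1)]
\item $f$ is a \emph{homomorphism} if $uEv$ implies $f(u)Ff(v)$, and a \emph{reduction} if the converse holds as well. We write $E\leq_B F$ if a reduction exists. $E$ is \emph{smooth} if it reduces to equality on $2^\omega$.
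\item A homomorphism $f$ is \emph{class-bijective} if it maps each $E$-class bijectively onto an $F$-class. It is \emph{smooth} if $E\res f^{-1}(u')$ is smooth for each $u'\in X'$.
\end{enumerate}
\end{definition}

Reductions and class-bijective homomorphisms are smooth. By the Schr\"oder--Bernstein argument, $E\sqsubseteq^i_B F\sqsubseteq^i_B E$ implies that $E$ and $F$ are Borel isomorphic.

\begin{definition}
A family $(E_x)_{x\in Q}$ of equivalence relations on $2^\omega$ is a \emph{Borel family} if $\{(x,\alpha,\beta):\alpha E_x\beta\}$ is Borel.
\end{definition}

\begin{remark}\label{rem_codes}
The Borel codes of Borel equivalence relations form a coanalytic set, as do the codes of the countable ones. On these sets, reducibility and isomorphism are $\Sig$: each asserts the existence of codes for Borel maps satisfying a coanalytic condition (cf.~\cite{AK}). A Borel family yields a Borel map sending $x$ to a code for $E_x$. Our completeness statements are to be understood in this sense. In particular, the class $\Sig$ in Theorems~\ref{th_main} and~\ref{th_tree} cannot be enlarged.
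\end{remark}

\begin{definition}
A \emph{free $\Z$-space} is a standard Borel space with a free Borel action of $\Z$, written $(u,n)\mapsto u+n$. Let $f\colon X\to X'$ be a Borel map between free $\Z$-spaces.
\begin{enumerate}[(1)]
\item $f$ is \emph{equivariant} if $f(u+1)=f(u)+1$ for all $u$.
\item $f$ is \emph{piecewise affine} if there are Borel sets $B_j$ covering $X$ and nonzero rationals $r_j$, for $j\in\omega$, such that whenever $u,u+n\in B_j$ we have $r_jn\in\Z$ and $f(u+n)=f(u)+r_jn$.
\end{enumerate}
\end{definition}

Equivariant maps are piecewise affine. The wider notion is needed only for Theorem~\ref{th_tree}.

\begin{notation}
For $v,w\in\omega^\omega$, we write $v\leq^*w$ (resp.\ $v=^*w$) if $v(n)\leq w(n)$ (resp.\ $v(n)=w(n)$) for all but finitely many $n$. A set $U\subseteq\omega^\omega$ is \emph{dominating} if for each $v\in\omega^\omega$ there is $w\in U$ with $v\leq^*w$.
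\end{notation}

\section{Free \texorpdfstring{$\Z$}{Z}-spaces realize every \texorpdfstring{$\Sig$}{Sigma-1-2} quasi-order}\label{sec_Z}

We start with a zero-one law. Its proof uses the topology associated with Hechler forcing (see~\cite{LabRep}).

\begin{lemma}\label{lem_zero_one}
Let $C_j$, $j\in\omega$, be Borel sets covering $\omega^\omega$. Let $h_j$ be a Borel map from $C_j$ to a standard Borel space such that $h_j(v)=h_j(w)$ whenever $v,w\in C_j$ and $v=^*w$. Then some $h_j$ is constant on a dominating subset of $C_j$.
\end{lemma}

\begin{proof}
The sets
\[ [s,v]=\{w\in\omega^\omega: s\subseteq w\text{ and }w(n)\geq v(n)\text{ for all }n\geq|s|\}, \]
for $s\in\omega^{<\omega}$ and $v\in\omega^\omega$, form a basis of a topology refining the usual one. Category notions in this proof refer to the finer topology. It is a Baire topology: if the sets $[s_i,v_i]$ decrease and the lengths $|s_i|$ strictly increase, then $\bigcup_i s_i$ belongs to all of them.

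A permutation of $\omega^n$, applied to the first $n$ coordinates, is a homeomorphism which preserves each $=^*$-class. Any two nonempty open sets contain basic sets $[s,v]$ and $[t,w]$ with $|s|=|t|$. One of our homeomorphisms carries $[s,v]$ to $[t,v]$, which meets $[t,w]$. By the topological zero-one law \cite[8.46]{kechris}, each $=^*$-invariant Borel set is therefore meager or comeager.

Choose $j$ with $C_j$ nonmeager. The $=^*$-saturation of $C_j$ is Borel, hence comeager, and $h_j$ extends to an invariant Borel map on it. Applying the zero-one law to the preimages of a countable separating family, we see that this extension is constant on a comeager set. So $h_j$ is constant on a nonmeager set $U\subseteq C_j$. For each $v$, the set $\{w:v\leq^*w\}=\bigcup_s[s,v]$ is open and dense, so it meets $U$.
\end{proof}

\begin{definition}
For a tree $T$ on $\omega$, let $D(T)$ be the set of all $w\in\omega^\omega$ such that no infinite branch $b$ of $T$ satisfies $b\leq^*w$.
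\end{definition}

\begin{observation}\label{obs_D}
The set $D(T)$ is $=^*$-invariant. It equals $\omega^\omega$ if $T$ is well-founded, and it is not dominating otherwise. Moreover, $\{(T,w):w\in D(T)\}$ is Borel. Indeed, by K\"onig's lemma, $w\notin D(T)$ if and only if one of the countably many $v=^*w$ has the following property: for every $n$ there is $s\in T\cap\omega^n$ with $s(i)\leq v(i)$ for all $i<n$.
\end{observation}

Let $\Z_2\supseteq\Z$ be the ring of $2$-adic integers.

\begin{lemma}\label{lem_lacunary}
If $(c_i)$ is a bounded sequence of integers and the $2$-adic sum $\sum_i c_i2^{i^2}$ lies in $\Z$, then $c_i=0$ for all large $i$.
\end{lemma}

\begin{proof}
Let $m$ be the sum and let $m_n=\sum_{i<n}c_i2^{i^2}$. Then $2^{n^2}$ divides $m-m_n$, while $|m-m_n|=O(2^{(n-1)^2})$. So $m_n=m$ for all large $n$.
\end{proof}

\begin{definition}
Fix a bijection $k\colon 2^{<\omega}\times\omega\to\omega$. For $a\in2^\omega$ and $w\in\omega^\omega$, let
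\[ \xi(a,w)=\sum_{n\in\omega}2^{\,k(a\res n,\,w(n))^2}\in\Z_2. \]
\end{definition}

The exponents in this sum are pairwise distinct. The map $\xi$ is continuous and injective, and $v=^*w$ implies $\xi(a,v)-\xi(a,w)\in\Z$.

For the rest of the section, fix a $\Sig$ quasi-order $R$ on $2^\omega$. As the well-founded trees form a complete coanalytic set, there is a Borel map $(x,z,y)\mapsto T(x,z,y)$ from $(2^\omega)^3$ to the trees on $\omega$ such that
\[ xRy\iff\exists z\in 2^\omega\ \big(T(x,z,y)\text{ is well-founded}\big). \]

\begin{definition}\label{def_X}
A \emph{path} from $x_0$ to $x_n$ is an arbitrary sequence
\[ p=(x_0,z_1,x_1,\dots,z_n,x_n) \]
of elements of $2^\omega$, where $n\geq0$. Let $P$ be the space of paths. For $p$ as above, put
\[ a_p=x_0,\qquad D(p)=\bigcap_{1\leq i\leq n}D\big(T(x_{i-1},z_i,x_i)\big), \]
so that $D(p)=\omega^\omega$ when $n=0$. For $x\in2^\omega$, let
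\[ X_x=\{(p,\zeta)\in P\times\Z_2: p\text{ ends in }x\text{ and }\zeta\in\xi(a_p,w)+\Z\text{ for some }w\in D(p)\}, \]
with the action $(p,\zeta)+m=(p,\zeta+m)$.
\end{definition}

For each $m\in\Z$, the map $(p,w)\mapsto(p,\xi(a_p,w)+m)$ is a Borel injection on the Borel set $\{(p,w):w\in D(p)\}$. Hence $\{(x,u):u\in X_x\}$ is Borel by the Lusin--Souslin theorem, and each $X_x$ is a free $\Z$-space.

\begin{proposition}\label{prop_first}
For $x,y\in2^\omega$, the following are equivalent.
\begin{enumerate}[(1)]
\item $xRy$.
\item There is an injective equivariant Borel map $X_x\to X_y$.
\item There is a piecewise affine Borel map $X_x\to X_y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (1), and choose $z$ with $T(x,z,y)$ well-founded. Appending $(z,y)$ to a path $p$ ending in $x$ changes neither $a_p$ nor $D(p)$. So $(p,\zeta)\mapsto(p^\frown(z,y),\zeta)$ witnesses (2). Clearly (2) implies (3).

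\smallskip\noindent
Now let $f\colon X_x\to X_y$ be piecewise affine, with pieces $B_j$ and slopes $r_j=e_j/d_j$, where $d_j>0$ and $e_j\neq0$ are integers. For $w\in\omega^\omega$, let $u_w=((x),\xi(x,w))\in X_x$, and write $f(u_w)=(p(w),\zeta(w))$. On $C_j=\{w:u_w\in B_j\}$, define
\[ h_j(w)=\big(p(w),\ d_j\zeta(w)-e_j\xi(x,w)\big). \]
If $v,w\in C_j$ and $v=^*w$, then $u_v=u_w+n$ for the integer $n=\xi(x,v)-\xi(x,w)$. Thus $p(v)=p(w)$ and $\zeta(v)=\zeta(w)+r_jn$, whence $h_j(v)=h_j(w)$. By Lemma~\ref{lem_zero_one}, some $h_j$ has a constant value $(p,c)$ on a dominating set $U$. Put $d=d_j$, $e=e_j$ and $a=a_p$. By the definition of $X_y$, the path $p$ ends in $y$, and for each $w\in U$ there is $w'\in D(p)$ with
\[ d\,\xi(a,w')-e\,\xi(x,w)\in c+\Z. \]

\noindent
We show that $a=x$ and $U\subseteq D(p)$. Let $v\in U$, and choose $w\in U$ with $v(n)<w(n)$ for all large $n$. Then
\[ d\,\xi(a,v')-d\,\xi(a,w')-e\,\xi(x,v)+e\,\xi(x,w)\in\Z. \]
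Collect terms to write this element as $\sum_ic_i2^{i^2}$ with $(c_i)$ bounded. Let $n$ be large and let $i=k(x\res n,v(n))$. Then $c_i=0$ by Lemma~\ref{lem_lacunary}. The third term contributes $-e$ to $c_i$, and the fourth contributes nothing. So if $e>0$, the first term must contribute, which means that $a\res n=x\res n$ and $v'(n)=v(n)$. If $e<0$, the second term must contribute, which means that $a\res n=x\res n$ and $w'(n)=v(n)$. Hence $a=x$, and $v=^*v'$ or $v=^*w'$. In both cases $v\in D(p)$.

\smallskip\noindent
Thus $p=(x_0,z_1,\dots,z_n,x_n)$ is a path from $x$ to $y$ with $D(p)$ dominating. By Observation~\ref{obs_D}, each tree $T(x_{i-1},z_i,x_i)$ is well-founded, so $x_{i-1}Rx_i$ for $1\leq i\leq n$. Since $R$ is a quasi-order, $xRy$.
\end{proof}

\section{The Coxeter group construction}\label{sec_groups}

\begin{definition}
Let $I$ be a set, and let $m(i,j)=m(j,i)\in\{2,3,\dots,\infty\}$ be given for distinct $i,j\in I$. The associated \emph{Coxeter group} $W$ has generating set $I$ and relators $i^2$ for $i\in I$ and $(ij)^{m(i,j)}$ for $m(i,j)<\infty$. For $J\subseteq I$, we let $W_J$ be the subgroup generated by $J$.
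\end{definition}

\begin{fact}[{\cite[Theorem 4.1.6]{davis}, \cite[Proposition 2.87]{AB}}]\label{fact_cox}
Suppose that $I$ is finite.
\begin{enumerate}[(1)]
\item $W_J$ is the Coxeter group associated with the restriction of $m$ to $J$.
\item Every finite subgroup of $W$ is conjugate into some finite $W_J$.
\end{enumerate}
\end{fact}

An \emph{oriented graph} is a pair $\Gamma=(V,\to)$, where $\to$ is an irreflexive binary relation such that $s\to t$ and $t\to s$ never hold together. A homomorphism of oriented graphs is a map preserving $\to$. The next definition is modelled on the construction in \cite[Section~4]{GLNP}. The blocks are the same, but the relations between blocks are changed so as to record the direction of an edge.

\begin{definition}\label{def_W}
Let $\Gamma=(V,\to)$ be an oriented graph. The Coxeter group $W(\Gamma)$ has generators $s_1,s_2,s_3,s_4$ for each $s\in V$, and the following labels.
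\begin{enumerate}[$\bullet$]
\item $m(s_i,s_j)=3$ if $|i-j|=1$, and $m(s_i,s_j)=2$ if $|i-j|>1$.
\item If $s\to t$, then $m(s_i,t_j)=2$ for $i\in\{1,3\}$ and $j\in\{1,2\}$.
\item All other unordered pairs have label $\infty$.
\end{enumerate}
We call $S(s)=\langle s_1,\dots,s_4\rangle$ the \emph{block} of $s$.
\end{definition}

\begin{remark}\label{rem_retract}
For $U\subseteq V$, sending the generators of all blocks outside $U$ to $1$ defines a homomorphism $\rho_U\colon W(\Gamma)\to W(\Gamma\res U)$. It is a left inverse of the natural map $W(\Gamma\res U)\to W(\Gamma)$, so we regard $W(\Gamma\res U)$ as a retract of $W(\Gamma)$. In particular, $S(s)$ is the symmetric group $S_5$, with $s_i$ corresponding to the transposition $(i\ \ i{+}1)$. Let $A(s)\cong A_5$ be its alternating subgroup. The retraction $\rho_{\{s\}}$ maps each conjugate of $A(s)$ isomorphically onto $A(s)$, and it kills each conjugate of $A(t)$ for $t\neq s$.
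\end{remark}

\begin{lemma}\label{lem_vertices}
Every subgroup $A\cong A_5$ of $W(\Gamma)$ is conjugate to $A(s)$ for exactly one vertex $s$.
\end{lemma}

\begin{proof}
Uniqueness follows from Remark~\ref{rem_retract}. For existence we may assume that $\Gamma$ is finite, because $A$ lies in $W(\Gamma\res U)$ for a finite $U$. By Fact~\ref{fact_cox}, a conjugate of $A$ lies in a finite $W_J$, and no pair from $J$ has label $\infty$. So elements of $J$ from different blocks commute. If $J$ contained no generator of the form $s_4$, then $W_J$ would be generated by pairwise commuting subgroups of the groups $\langle s_1,s_2,s_3\rangle\cong S_4$. It would then be solvable, which is impossible. So $s_4\in J$ for some $s$. As $s_4$ has label $\infty$ with all generators of other blocks, $W_J\leq S(s)$. The only subgroup of $S(s)$ isomorphic to $A_5$ is $A(s)$.
\end{proof}

\begin{lemma}\label{lem_edges}
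For vertices $s,t$ of $\Gamma$, we have $s\to t$ if and only if some element $a$ of order $2$ in a conjugate of $A(s)$ commutes with some element $b$ of order $3$ in a conjugate of $A(t)$.
\end{lemma}

\begin{proof}
If $s\to t$, take $a=s_1s_3$ and $b=t_1t_2$.

\smallskip\noindent
Conversely, let $a,b$ be as stated. If $s=t$, then $\rho_{\{s\}}(ab)$ is an element of order $6$ in $A(s)$, and $A_5$ has no such element. So $s\neq t$. After applying $\rho_{\{s,t\}}$ and conjugating, we may assume that $V=\{s,t\}$ and $b\in A(t)$. Suppose that $s\to t$ fails. Then every relator involves only generators of $S(t)$, or only generators from $\{t_1,t_3,s_1,\dots,s_4\}$. By Fact~\ref{fact_cox}(1),
\[ W(\Gamma)=S(t)*_{\langle t_1,t_3\rangle}\langle t_1,t_3,s_1,\dots,s_4\rangle. \]
In the Bass--Serre tree of this amalgam~\cite{serre}, edge stabilizers have order $4$. So $b$ fixes no edge, and its only fixed vertex is the base vertex with stabilizer $S(t)$. Since $a$ commutes with $b$, it fixes this vertex too, and so $a\in S(t)$. But then $a=\rho_{\{t\}}(a)=1$, a contradiction.
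\end{proof}

\begin{lemma}\label{lem_induced}
Let $\varphi\colon W(\Gamma)\to W(\Delta)$ be a homomorphism which kills no $A(s)$. There is a homomorphism of oriented graphs $\varphi_*\colon\Gamma\to\Delta$ such that $\varphi(A(s))$ is conjugate to $A(\varphi_*(s))$ for each $s$.
\end{lemma}

\begin{proof}
Since $A_5$ is simple, $\varphi$ is injective on each $A(s)$, so Lemma~\ref{lem_vertices} defines $\varphi_*$. If $s\to t$, then $\varphi(s_1s_3)$ and $\varphi(t_1t_2)$ commute and have orders $2$ and $3$. By Lemma~\ref{lem_edges}, $\varphi_*(s)\to\varphi_*(t)$.
\end{proof}

We now specialize to a graph whose only endomorphisms are translations.

\begin{definition}
Let $L$ be the oriented graph on $\Z$ with edges $s\to s+1$. Put
\[ G=\SL_3(\Z)\times W(L),\qquad H=G\rtimes\langle\tau\rangle, \]
where $\tau$ has infinite order, centralizes $\SL_3(\Z)$, and satisfies $\tau s_i\tau^{-1}=(s+1)_i$. Let $\pi\colon H\to\Z$ be the homomorphism with kernel $G$ and $\pi(\tau)=1$.
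\end{definition}

\begin{proposition}\label{prop_shift}
Let $\varphi\colon G\to H$ be a homomorphism.
\begin{enumerate}[(1)]
\item $\varphi(G)\leq G$.
\item If $\ker\varphi$ is finite, there is a unique integer $\sh(\varphi)$ such that $\varphi(A(s))$ is conjugate in $G$ to $A(s+\sh(\varphi))$ for all $s\in\Z$.
\item If $\ker\varphi$ is finite, $h_1,h_2\in H$ and $\varphi'(g)=h_1\varphi(h_2gh_2^{-1})h_1^{-1}$, then
\[ \sh(\varphi')=\sh(\varphi)+\pi(h_1)+\pi(h_2). \]
\end{enumerate}
\end{proposition}

\begin{proof}
The group $G$ is generated by the perfect group $\SL_3(\Z)$ and by involutions, so it has no nonzero homomorphism to $\Z$. This gives (1).

\smallskip\noindent
For (2), let $1\neq a\in A(s)$ and $t\neq s$. Since $\langle S(s),t_4\rangle=S(s)*\langle t_4\rangle$, the element $a\cdot t_4at_4$ has infinite order. It lies in the normal closure of $a$, so $\varphi(a)\neq1$. Thus $\varphi(A(s))\cong A_5$. The group $\SL_3(\Z)$ has no element of order $5$, as the fifth cyclotomic polynomial has degree $4$. So the simple group $\varphi(A(s))$ projects trivially to $\SL_3(\Z)$, that is, it lies in $W(L)$. Now apply Lemma~\ref{lem_induced} to $\varphi\res W(L)$ followed by the projection onto $W(L)$. The resulting endomorphism of $L$ is a translation, and we let $\sh(\varphi)$ be its value at $0$. Uniqueness follows from Lemma~\ref{lem_vertices}, since subgroups of $W(L)$ that are conjugate in $G$ are conjugate in $W(L)$.

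\smallskip\noindent
For (3), note that conjugation by $h\in H$ carries the $G$-conjugacy class of $A(s)$ to that of $A(s+\pi(h))$.
\end{proof}

To pass from groups to equivalence relations we need Popa's theorem.

\begin{fact}[{\cite[Corollary 0.2]{popa}}]\label{fact_popa}
Let $K$ be a countable group with an infinite normal subgroup having property (T), and let $K\curvearrowright(\Omega,\mu)$ be a Bernoulli action. Let $K'$ be a countable group, and let $\alpha\colon K\times\Omega\to K'$ be a Borel cocycle, that is, $\alpha(gg',\eta)=\alpha(g,g'\eta)\alpha(g',\eta)$. Then there are a Borel map $b\colon\Omega\to K'$ and a homomorphism $\varphi\colon K\to K'$ such that $b(g\eta)\alpha(g,\eta)b(\eta)^{-1}=\varphi(g)$ for all $g$ and almost all $\eta$.
\end{fact}

\begin{definition}\label{def_E}
Let $\Omega$ be the free part of the shift action of $H$ on $[0,1]^H$, and let $\mu$ be the product of Lebesgue measures, for which $\Omega$ is conull. Given a free $\Z$-space $X$, let $E(X)$ be the orbit equivalence relation of the free action of $H$ on $X\times\Omega$ defined by
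\[ h\cdot(u,\eta)=(u+\pi(h),h\eta). \]
\end{definition}

As a $G$-space, $(\Omega,\mu)$ is the Bernoulli shift with base $[0,1]^\Z$, up to a null set. Fact~\ref{fact_popa} applies to it because $\SL_3(\Z)$ has property (T). The action is mixing, so every infinite subgroup of $G$ acts ergodically, and the diagonal action of $G$ on $\Omega^2$ is ergodic.

\begin{theorem}\label{th_transfer}
For free $\Z$-spaces $X$ and $X'$, there is an equivariant Borel map $X\to X'$ if and only if there is a smooth Borel homomorphism from $E(X)$ to $E(X')$. If there is an injective equivariant Borel map $X\to X'$, then $E(X)\sqsubseteq^i_B E(X')$.
\end{theorem}

\begin{proof}
If $f\colon X\to X'$ is equivariant, then $f\times\mathrm{id}_\Omega$ is an $H$-equivariant map between free actions. So it is class-bijective, and in particular smooth. If $f$ is injective, it witnesses $E(X)\sqsubseteq^i_BE(X')$.

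\smallskip\noindent
Conversely, let $\Phi\colon X\times\Omega\to X'\times\Omega$ be a smooth Borel homomorphism. A \emph{chart at} $u\in X$ is a triple $(b,\varphi,u')$, where $b\colon\Omega\to H$ is Borel, $\varphi\colon G\to H$ is a homomorphism and $u'\in X'$, such that the associated map
\[ \Psi(\eta)=b(\eta)\cdot\Phi(u,\eta) \]
satisfies, for almost all $\eta$,
\[ \Psi(\eta)\in\{u'\}\times\Omega\qquad\text{and}\qquad\Psi(g\eta)=\varphi(g)\cdot\Psi(\eta)\ \text{ for all }g\in G. \]

\begin{claim}
There is a chart at each $u\in X$. In every chart, $\ker\varphi$ is finite.
\end{claim}

\begin{claimproof}
For $g\in G$ we have $g\cdot(u,\eta)=(u,g\eta)$. So there is a unique $\alpha(g,\eta)\in H$ with $\Phi(u,g\eta)=\alpha(g,\eta)\cdot\Phi(u,\eta)$, and $\alpha$ is a Borel cocycle. Take $b$ and $\varphi$ from Fact~\ref{fact_popa}. Then $\Psi(g\eta)=\varphi(g)\cdot\Psi(\eta)$ almost everywhere. By Proposition~\ref{prop_shift}(1), the first coordinate of $\Psi$ is almost everywhere $G$-invariant, so it is almost everywhere equal to a constant $u'$. This gives a chart.

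\smallskip\noindent
Suppose that $\ker\varphi$ is infinite in some chart at $u$. This subgroup acts ergodically and leaves $\Psi$ invariant, so $\Psi$ is constant almost everywhere. As $H$ is countable, $\Phi(u,\cdot)$ is constant on a Borel set $B$ of positive measure. Since $\Phi$ is smooth, so is $E(X)\res(\{u\}\times B)$. Since $X$ is free, this relation is the restriction to $B$ of the orbit equivalence relation of $G$. A reduction of it to equality extends to a $G$-invariant Borel map on $GB$ which separates orbits. By ergodicity one $G$-orbit is conull, contrary to the fact that $\mu$ has no atoms.
\end{claimproof}

\begin{claim}
The point $f(u)=u'-\sh(\varphi)$ of $X'$ does not depend on the choice of a chart $(b,\varphi,u')$ at $u$.
\end{claim}

\begin{claimproof}
Let $(b_i,\varphi_i,u_i')$, $i=1,2$, be charts at $u$, with associated maps $\Psi_i$. Put $c(\eta)=b_2(\eta)b_1(\eta)^{-1}$, so that $\Psi_2(\eta)=c(\eta)\cdot\Psi_1(\eta)$. As $H$ acts freely,
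\[ c(g\eta)=\varphi_2(g)\,c(\eta)\,\varphi_1(g)^{-1} \]
for all $g\in G$ and almost all $\eta$. Hence $\{(\eta,\theta):c(\eta)=c(\theta)\}$ is invariant under the diagonal action of $G$, up to a null set. It has positive measure because $H$ is countable, so it is conull. Thus $c$ is almost everywhere equal to some $h\in H$. Then $u_2'=u_1'+\pi(h)$ and $\varphi_2(g)=h\varphi_1(g)h^{-1}$ for all $g$. By Proposition~\ref{prop_shift}(3), $\sh(\varphi_2)=\sh(\varphi_1)+\pi(h)$.
\end{claimproof}

\begin{claim}
$f(u+1)=f(u)+1$ for all $u\in X$.
\end{claim}

\begin{claimproof}
Let $(b,\varphi,u')$ be a chart at $u$, with associated map $\Psi$. Since $(u+1,\eta)=\tau\cdot(u,\tau^{-1}\eta)$, the points $\Phi(u+1,\eta)$ and $\Psi(\tau^{-1}\eta)$ lie in the same $H$-orbit. So there is a Borel map $b^+\colon\Omega\to H$ with
\[ b^+(\eta)\cdot\Phi(u+1,\eta)=\Psi(\tau^{-1}\eta). \]
Put $\varphi^+(g)=\varphi(\tau^{-1}g\tau)$. As $\tau$ preserves $\mu$, for almost all $\eta$ the point $\Psi(\tau^{-1}\eta)$ has first coordinate $u'$, and $\Psi(\tau^{-1}g\eta)=\varphi^+(g)\cdot\Psi(\tau^{-1}\eta)$ for all $g\in G$. Thus $(b^+,\varphi^+,u')$ is a chart at $u+1$. By Proposition~\ref{prop_shift}(3), $\sh(\varphi^+)=\sh(\varphi)-1$.
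\end{claimproof}

\begin{claim}
The map $f$ is Borel.
\end{claim}

\begin{claimproof}
Fix a sequence $(b_n)$ which is dense among the Borel maps $\Omega\to H$ for the pseudometric $\mu(\{b\neq b'\})$. For $w\in\omega^\omega$, let $b^w(\eta)$ be the eventual value of the sequence $(b_{w(n)}(\eta))_n$ if there is one, and $1$ otherwise. The map $(w,\eta)\mapsto b^w(\eta)$ is Borel. By the Borel--Cantelli lemma, each Borel map $\Omega\to H$ agrees almost everywhere with some $b^w$. Changing $b$ on a null set does not affect whether $(b,\varphi,u')$ is a chart. Therefore $f(u)=u''$ if and only if there are $w\in\omega^\omega$, $\varphi\in H^G$ and $n\in\Z$ such that
\[ (b^w,\varphi,u''+n)\text{ is a chart at }u\quad\text{and}\quad\varphi(A(0))\text{ is conjugate in $G$ to }A(n). \]
The displayed condition is Borel, since the quantifier ``for almost all $\eta$'' preserves Borelness \cite[17.25]{kechris}. So $f$ has an analytic graph, and is Borel by \cite[14.12]{kechris}.
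\end{claimproof}

\noindent
By the four claims, $f\colon X\to X'$ is an equivariant Borel map.
\end{proof}

The two steps can now be combined.

\begin{proof}[Proof of Theorem~\ref{th_main}]
We may identify $Q$ with a Borel subset of $2^\omega$ and add the diagonal of $2^\omega$ to $R$. So assume that $Q=2^\omega$, and let $X_x$ be as in Definition~\ref{def_X}. By Proposition~\ref{prop_first} and Theorem~\ref{th_transfer}, the relations $E(X_x)$ satisfy (1) and (2).

It remains to move them to $2^\omega$ uniformly. The set $Z=\{(x,u,\eta):u\in X_x,\ \eta\in\Omega\}$ is Borel, and $H$ acts on it in a Borel way. There is a Borel injection $Z\to2^\omega\times2^\omega$ preserving the first coordinate. For a fixed $\eta_0\in\Omega$, the map
\[ (x,w)\mapsto\big(x,((x),\xi(x,w)),\eta_0\big) \]
is such an injection in the other direction. The Schr\"oder--Bernstein construction yields a Borel bijection $Z\to2^\omega\times2^\omega$ preserving the first coordinate. It carries the relations $E(X_x)$ to the required Borel family.
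\end{proof}

\section{The treeable case}\label{sec_tree}

\begin{notation}
Fix a subgroup $\Lambda\cong\mathbb F_2$ of $\SL_2(\Z)$, a homomorphism $\chi$ from $\Lambda$ onto $\Z$, and $\sigma\in\Lambda$ with $\chi(\sigma)=1$. The kernel $N$ of $\chi$ is non-amenable. Let $Y$ be the free part of the usual action of $\SL_2(\Z)$ on the torus $\mathbb T^2$. It is conull for the Haar measure $\nu$. Let $E_N$ be the orbit equivalence relation of $N$ on $Y$.
\end{notation}

\begin{fact}[{\cite{JS}; see \cite[Appendix A]{HK}}]\label{fact_JS}
Suppose that a countable group acts on a standard probability space preserving the measure, and that its representation on the $L^2$-functions of mean zero has no almost invariant unit vectors. Then each Borel homomorphism from its orbit equivalence relation to a hyperfinite relation, that is, to the orbit equivalence relation of a Borel $\Z$-action, maps a conull set into a single class.
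\end{fact}

\begin{remark}\label{rem_gap}
As is well known, Fact~\ref{fact_JS} applies to $N\curvearrowright(Y,\nu)$. Indeed, the representation in question is $\ell^2(\Z^2\setminus\{0\})$, and nonzero vectors of $\Z^2$ have cyclic stabilizers. So it is weakly contained in the regular representation of the non-amenable group $N$. In particular, $N$ acts ergodically. Also, $E_N\res B$ is not hyperfinite for any Borel set $B$ of positive measure. Otherwise a Borel map sending each point of $NB$ to a point of $B$ in its orbit, extended by a constant, would contradict Fact~\ref{fact_JS}.
\end{remark}

\begin{fact}[{Projective separability, \cite{CM}}]\label{fact_CM}
Let $E$ be a countable Borel equivalence relation on a standard probability space $(Z,\lambda)$ which is hyperfinite on no Borel set of positive measure. There is a Borel set $S\subseteq Z\times\mathbb T^2$ with countable vertical sections and the following property. If $B\subseteq Z$ is Borel and $\psi\colon B\to\mathbb T^2$ is a countable-to-one Borel homomorphism from $E\res B$ to the orbit equivalence relation of $\SL_2(\Z)$, then $(z,\psi(z))\in S$ for almost all $z\in B$.
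\end{fact}

\begin{definition}
Given a free $\Z$-space $X$, let $F(X)$ be the orbit equivalence relation of the free action of $\Lambda$ on $X\times Y$ defined by $g\cdot(u,\eta)=(u+\chi(g),g\eta)$.
\end{definition}

\begin{proposition}\label{prop_tree}
Let $X$ and $X'$ be nonempty free $\Z$-spaces. If $F(X)\leq_BF(X')$, then there is a piecewise affine Borel map $X\to X'$.
\end{proposition}

\begin{proof}
Let $\Phi=(\Phi_1,\Phi_2)$ be a Borel reduction. For $u\in X$, the map $\Phi_1(u,\cdot)$ is a homomorphism from $E_N$ to the orbit equivalence relation of $\Z$ on $X'$. By Fact~\ref{fact_JS}, it maps a conull set into one orbit. So the Borel set
\[ \{(u,u'):\nu(\{\eta:\Phi_1(u,\eta)=u'\})>0\} \]
has nonempty countable vertical sections. Let $f\colon X\to X'$ be a Borel uniformization of it, given by the Lusin--Novikov theorem. The set $Y_u=\{\eta:\Phi_1(u,\eta)\in f(u)+\Z\}$ is $N$-invariant and conull. Moving the values of $\Phi$ by suitable powers of $\sigma$, which keeps $\Phi$ a Borel reduction, we may assume that $\Phi_1(u,\eta)=f(u)$ for $\eta\in Y_u$.

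\smallskip\noindent
Put $\psi_u=\Phi_2(u,\cdot)$. As $X'$ is free, an element of $\Lambda$ carrying a point of $\{f(u)\}\times Y$ to another such point lies in $N$. Hence
\begin{equation}\label{eq_N}
\psi_u(g\eta)\in N\psi_u(\eta)\qquad\text{for }g\in N,\ \eta\in Y_u.
\end{equation}
Moreover $\psi_u$ is countable-to-one on $Y_u$, because $\Phi$ is a reduction. By Remark~\ref{rem_gap} and Fact~\ref{fact_CM}, there is one Borel set $S$ with countable vertical sections which contains the graph of each $\psi_u$ up to a null set. By the Lusin--Novikov theorem, $S$ is covered by countably many graphs of Borel functions, so each $\psi_u$ is described by a Borel map $Y\to\omega$. Therefore $\{\psi_u:u\in X\}$ is separable for the pseudometric $\nu(\{\psi\neq\psi'\})$. Choose $u_j\in X$, $j\in\omega$, such that the Borel sets
\[ B_j=\{u\in X:\nu(\{\psi_u\neq\psi_{u_j}\})<1/2\} \]
cover $X$. Fix $j$, and write $\psi=\psi_{u_j}$. For $n,m\in\Z$, let
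\[ Y_{n,m}=\{\eta\in Y:\psi(\sigma^n\eta)\in N\sigma^m\psi(\eta)\}. \]
By \eqref{eq_N} and the normality of $N$, this set is $N$-invariant up to a null set. So it is null or conull. Let $M$ be the set of pairs $(n,m)$ for which it is conull.

\begin{claim}
There is a nonzero rational $r_j$ such that $m=r_jn$ for all $(n,m)\in M$.
\end{claim}

\begin{claimproof}
Since $\sigma$ preserves $\nu$ and normalizes $N$, the set $M$ is a subgroup of $\Z^2$. If $(0,m)\in M$, then $m=0$, as $\Lambda$ acts freely on $Y$. If $(n,0)\in M$, then for almost all $\eta$ the points $\Phi(u_j,\sigma^n\eta)$ and $\Phi(u_j,\eta)$ lie in the same $N$-orbit. So some element of $\Lambda$ carries $(u_j,\eta)$ to $(u_j,\sigma^n\eta)$. This element must be $\sigma^n$, so $u_j+n=u_j$ and $n=0$. Thus $M$ meets both coordinate axes trivially. It follows that $M$ is either trivial, in which case we take $r_j=1$, or generated by one pair $(n,m)$ with $n,m\neq0$, in which case we take $r_j=m/n$.
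\end{claimproof}

\noindent
Finally, suppose that $u,u+n\in B_j$. By the definition of $B_j$, for a set of $\eta$ of positive measure we have both
\[ \Phi(u,\eta)=(f(u),\psi(\eta))\quad\text{and}\quad\Phi(u+n,\sigma^n\eta)=(f(u+n),\psi(\sigma^n\eta)). \]
These two points lie in the same $\Lambda$-orbit, since $(u+n,\sigma^n\eta)=\sigma^n\cdot(u,\eta)$. So $f(u+n)=f(u)+m$ for a unique integer $m$, and the element of $\Lambda$ carrying the first point to the second lies in $N\sigma^m$. Thus $Y_{n,m}$ has positive measure, whence $(n,m)\in M$ and $m=r_jn$. This shows that $f$ is piecewise affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_tree}]
As before we may assume that $Q=2^\omega$. If $xRy$, Proposition~\ref{prop_first} gives an injective equivariant Borel map $f\colon X_x\to X_y$, and $f\times\mathrm{id}_Y$ witnesses $F(X_x)\sqsubseteq^i_BF(X_y)$. This implies $F(X_x)\leq_BF(X_y)$, which in turn implies $xRy$ by Propositions~\ref{prop_tree} and~\ref{prop_first}. The relations $F(X_x)$ are moved to a Borel family on $2^\omega$ as in the proof of Theorem~\ref{th_main}.
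\end{proof}

For the last part of Corollary~\ref{cor_main}, recall from~\cite{CK} that a countable Borel equivalence relation is \emph{universally structurable} if, for some sentence of $L_{\omega_1\omega}$, it is $\sqsubseteq^i_B$-greatest among the countable Borel equivalence relations whose classes can be made into models of that sentence in a Borel way.

\begin{fact}[{\cite[Theorems 1.1 and 1.3]{CK}}]\label{fact_CK}
For each countable Borel equivalence relation $E$ there is a universally structurable $\widehat E$ such that a countable Borel equivalence relation $F$ has a class-bijective Borel homomorphism to $E$ if and only if $F\sqsubseteq^i_B\widehat E$.
\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
For (1), apply Theorem~\ref{th_tree} to a $\Sig$ equivalence relation $R$. If $xRy$, then $F_x\sqsubseteq^i_BF_y\sqsubseteq^i_BF_x$, so $F_x$ and $F_y$ are Borel isomorphic. Otherwise neither reduces to the other.

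\smallskip\noindent
For (2), apply Theorem~\ref{th_tree} to the union of the diagonal and the relation $\leq_B$ on codes of Borel equivalence relations. This is a $\Sig$ quasi-order by Remark~\ref{rem_codes}.

\smallskip\noindent
For (3), take $(E_x)$ from Theorem~\ref{th_main}. If $xRy$, then there are class-bijective homomorphisms $\widehat{E_x}\to E_x\to E_y$, so $\widehat{E_x}\sqsubseteq^i_B\widehat{E_y}$ by Fact~\ref{fact_CK}. Conversely, suppose that $\widehat{E_x}\leq_B\widehat{E_y}$. As $E_x\sqsubseteq^i_B\widehat{E_x}$, there is a reduction $f$ of $E_x$ to $\widehat{E_y}$. Let $g$ be a class-bijective homomorphism from $\widehat{E_y}$ to $E_y$. On each fibre of $g\circ f$, the map $f$ reduces $E_x$ to equality. So $g\circ f$ is a smooth homomorphism from $E_x$ to $E_y$, and $xRy$ by Theorem~\ref{th_main}(2).
\end{proof}

\end{document}
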